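\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{lemma}{Lemma}
\newtheorem{pro}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\Lip}{Lip}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\IT}{\mathbb{T}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\ddc}{\mathrm{dd}^c}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}[2]{\langle #1,#2\rangle}

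\title[Transposition and Ricci-flat metrics]{The Berglund-H\"ubsch-Chiodo-Ruan mirror symmetry for Ricci-flat metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that, in every dimension, Berglund-H\"ubsch-Chiodo-Ruan mirror orbifolds are mirror in the metric sense. At the large complex structure limit their Ricci-flat metrics collapse to the same metric space, and over almost all of it they carry asymptotically dual special Lagrangian torus fibrations.
\end{abstract}

\maketitle

\section{Introduction}

The rule of Berglund and H\"ubsch \cite{BH}, completed by Krawitz \cite{Kr}, produces one Calabi-Yau orbifold from another by transposing a matrix of exponents. Chiodo and Ruan \cite{CR} showed that it reflects the Hodge diamond. Hodge numbers are a weak test of mirror symmetry, and for K3 surfaces an empty one. This led Artebani, Boissi\`ere and Sarti \cite{ABS} to compare the rule with the lattice mirror symmetry of K3 surfaces with an involution; see \cite{CLPS,BCDP} for other automorphisms. That test exists only in dimension two. A geometric test which makes sense in every dimension is the conjecture of Strominger, Yau and Zaslow \cite{SYZ}, in the limiting form of Gross-Wilson \cite{GW} and Kontsevich-Soibelman \cite{KS}: the Ricci-flat metrics of mirror families should collapse to one and the same base, along dual tori. We prove that the transposition rule has this property.

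Let $W$ be a non-degenerate invertible polynomial in $d+2$ variables, $d\geq 1$, which defines a Calabi-Yau hypersurface in a weighted projective space $\IP(w)$. Let $G$ be a group of diagonal symmetries with $J_W\subset G\subset \SL(W)$, and put $\widetilde G=G/J_W$. The orbifold $[W/\widetilde G]$ is the member $t=\infty$ of the pencil
$$
X_t=\big[\{z_1\cdots z_{d+2}+tW=0\}/\widetilde G\big],
$$
whose large complex structure limit is $t=0$. We give $X_t$ its Ricci-flat orbifold metric in the class $\frac{2\pi}{|\log|t||}\,c_1(\IP(w))$, and its volume measure normalized to mass one. The pencil $X_t^T$ is defined in the same way from $(W^T,G^T)$.

\begin{theorem}\label{main}
For every $(W,G)$ as above, the following hold as $t\to 0$.
\begin{itemize}
\item[a)] $X_t$ and $X_t^T$ converge, in the measured Gromov-Hausdorff sense, to the same compact space $Z$.
\item[b)] An open subset $R\subset Z$ of full measure is a Riemannian manifold of dimension $d$ with two Legendre dual affine structures. In each of them the metric is the Hessian of a function with constant Hessian determinant.
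\item[c)] Over any compact subset of $R$, the metrics of $X_t$ and $X_t^T$ are smoothly asymptotic to the semi-flat metrics of these two structures, and both orbifolds are fibred by special Lagrangian tori. Dilated by $|\log|t||/2\pi$, the fibres of $X_t$ and $X_t^T$ over a point of $R$ converge to dual flat tori.
\end{itemize}
\end{theorem}

The two affine structures are explicit: they come from an optimal transport problem between the boundaries of two simplices, with the cost (\ref{cost}). We do not determine the topology of $Z$, and we say nothing about singular fibres.

The ambient spaces need not be Gorenstein, and these pairs are not in general pairs of Batyrev \cite{Ba}. We use no reflexive polytope, no crepant resolution and no semistable model. In fact we prove the theorem for the polytope duality of Artebani, Comparin and Guilbot \cite{ACG}, which contains both constructions, whenever the hypersurfaces are quasismooth in simplicial toric varieties (Theorem \ref{general}).

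For K3 surfaces the collapse was described in \cite{GW,OO}. In higher dimension, special Lagrangian fibrations on most of \emph{one} degenerating manifold were found by Li, first for the Fermat family \cite{Li1} and recently in general \cite{Li3}, using the bases of Blum and Liu \cite{BL}. That the dual base appearing there is the base of the mirror family is stated as a proposal in \cite[Remark 4.8]{Li3}. The closest works to ours are \cite{HJMM,Li2,AH}. They introduced optimal transport between boundaries of polytopes for this problem, with the bilinear cost, and the Legendre symmetry is visible in the cases where that cost gives the solution. In the reflexive case it does so when no vertex is orthogonal to a vertex of the polar polytope \cite{Li2}. Andreasson and Hultgren \cite{AH} showed that it often fails, and it fails for invertible polynomials too (Example \ref{chain}).

We correct the bilinear cost by the area of a staircase. The corrected cost is symmetric, and in each of its variables it is realized by holomorphic sections on the corresponding orbifold. Its mixed Hessian is an integral matrix with non-zero determinant, and this forces the Monge-Amp\`ere equation on both sides at once. To compare the global limits we perturb the transport problem and show that they have the same Green operator.

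Section 2 puts the pencils in toric form and states the general result. Section 3 solves the transport problem. In section 4 we relate its solution to the Ricci-flat metrics, and in section 5 we identify the two limits and conclude.

\section{The Berglund-H\"ubsch-Chiodo-Ruan pencils}

\subsection{Dual pairs}
Let $M$ and $N$ be dual lattices of rank $d+1$.

\begin{definition}
A \emph{dual pair} consists of finite sets $\cM\subset M$ and $\cN\subset N$, whose convex hulls contain the origin in their interiors and which satisfy
\begin{equation}\label{pair}
\pa mn\geq -1\qquad (m\in\cM,\ n\in\cN),
\end{equation}
together with positive real numbers $\mu_m$, $\nu_n$. We put
$$
a_m(x)=\pa mx+\mu_m,\qquad b_n(p)=\pa pn+\nu_n,
$$
$$
P=\{x\in N_\IR: a_m(x)\geq0\ \ \forall m\},\qquad Q=\{p\in M_\IR: b_n(p)\geq0\ \ \forall n\}.
$$
We require that $P$ and $Q$ are simple and that each $a_m$ and each $b_n$ cuts out a facet.
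\end{definition}

These are the good pairs of \cite{ACG}, with polarizations added. The \emph{transposed} pair exchanges $(\cM,\mu)$ with $(\cN,\nu)$, and its objects carry a superscript $T$. For each $m\in\cM$ some $n\in\cN$ has $\pa mn=-1$, and conversely. In particular all these vectors are primitive.

Let $B=\partial P$ and $B^T=\partial Q$. Their facets have tangent lattices $m^\perp\cap N$ and $n^\perp\cap M$, hence Lebesgue measures $\dd x$ and $\dd p$, of total masses $V$ and $V^T$. We write $\lambda=\dd x/V$ and $\lambda^T=\dd p/V^T$. Determinants are always taken in lattice coordinates.

\subsection{Degenerations}
Let $Y$ be the toric orbifold of the normal fan of $Q$. It has torus $\IT=N\otimes\IC^*$, homogeneous coordinates $z_n$ and invariant divisors $D_n$, for $n\in\cN$. The class of $D=\sum\nu_nD_n$ is K\"ahler. For $s>0$ and complex numbers $c_m$ of modulus one, which may depend on $s$, put
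$$
u_m=c_me^{-s\mu_m}z^m,\qquad X_s=\Big\{\prod_n z_n\cdot\Big(1+\sum_m u_m\Big)=0\Big\}\subset Y,
$$
where $z^m=\prod_n z_n^{\pa mn}$. By (\ref{pair}) this is an anticanonical hypersurface. It contains no $D_n$, and it is connected because $H^1(Y,K_Y)=0$. Throughout, $C$ denotes positive constants independent of $s$.

\begin{definition}
A sequence $X_s$ with $s\to\infty$ is a \emph{regular degeneration} if the $X_s$ are quasismooth and
\begin{equation}\label{nd}
\max_m|u_m|\leq C\,\Big|\sum_m u_m\,m\Big|\quad\text{on } X_s\cap\IT.
\end{equation}
\end{definition}

Such an $X_s$ is an orbifold with a holomorphic volume form $\Omega$, given by a residue. By Yau's theorem for orbifolds \cite{Jo} it has a unique Ricci-flat K\"ahler form $\omega_s$ in the class $\frac{2\pi}{s}[D]$. Since $D^d\cdot D_n$ is $d!$ times the volume of a facet of $Q$, we have
\begin{equation}\label{total}
\int_{X_s}\omega_s^d=(2\pi/s)^d\,d!\,V^T.
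\end{equation}
We denote by $\vol_s$ the volume measure normalized to mass one.

\begin{theorem}\label{general}
Let $X_s$ and $X_s^T$ be regular degenerations of a dual pair and of its transpose. Then statements a), b), c) of Theorem \ref{main} hold for them, with $s$ in place of $|\log|t||$.
\end{theorem}

\begin{remark}
Condition (\ref{nd}) holds for large $s$ if the $c_m$ are fixed and general. Otherwise, normalizing the vectors $(1,u_m)$ and passing to a limit, we would find a partial sum of $1+\sum c_mz^m$ whose zero set in $\IT$ is singular.
\end{remark}

\subsection{Invertible polynomials}
Write $W=\sum_j\prod_i z_i^{a_{ji}}$, $A=(a_{ji})$ and $e=(1,\dots,1)$. The polynomial $W^T$ has matrix $A^T$ and is again non-degenerate \cite{KrS}. The charges $q=A^{-1}e$ and $q^T=(A^T)^{-1}e$ are positive, and each vector has sum one. The group $J_W$ is generated by $\exp(2\pi i q)$, and $\SL(W)$ consists of the diagonal symmetries of determinant one. In additive notation,
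$$
G^T=\{(A^T)^{-1}k \bmod \IZ^{d+2}:\ k\in\IZ^{d+2},\ z^k \text{ is $G$-invariant}\}.
$$
Let $M\subset\IZ^{d+2}$ be the lattice of exponents of the $G$-invariant Laurent monomials of degree zero. Let $m_j\in M$ be the $j$-th row of $A$ minus $e$, and let $n_i\in N$ be the $i$-th coordinate function. Take all $\mu_{m_j}$ and $\nu_{n_i}$ equal to $1$. The first assertion below is known \cite{Bo,Sh,ACG}.

\begin{lemma}\label{bhk}
These data form a dual pair, whose transpose is the pair of $(W^T,G^T)$. For any sequence of small $t\to0$, the $X_t$ form a regular degeneration with $s=|\log|t||$.
\end{lemma}

\begin{proof}
We have $\pa{m_j}{n_i}=a_{ji}-1$. The $m_j$ span $M_\IR$ with the single relation $\sum q_j^Tm_j=0$, and the $n_i$ span $N_\IR$ with the single relation $\sum q_in_i=0$. Thus $P$ and $Q$ are simplices and $Y=[\IP(w)/\widetilde G]$.

The exponent of a $G$-invariant monomial lies in $M+\IZ e$. Any $m\in M$ can be written as $\sum\ell_jm_j$ with $\sum\ell_j=0$, and then $(A^T)^{-1}m=\ell$. So $G^T$ is generated by $q^T$ and these vectors $\ell$. The map $x\mapsto k=(\pa{m_j}x)_j$ identifies $N_\IR$ with $\{q^T\cdot k=0\}$, and $\ell\cdot k=\pa mx$. Hence it identifies $N$ with the lattice of $G^T$-invariant monomials of degree zero. It sends $n_i$ to the $i$-th row of $A^T$ minus $e$.

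As $W$ is non-degenerate, $X_t$ is quasismooth for all but finitely many $t$. The vectors $(1,m_j)$ form a basis of $\IR\oplus M_\IR$, and $\sum u_{m_j}=-1$ on $X_t$. Therefore
$$
|u_{m_j}+q_j^T|\leq C\,\Big|\sum_m u_m\,m\Big|\quad\text{for all } j.
$$
Since $\prod_j|u_{m_j}|^{q_j^T}=|t|$, one of the $u_{m_j}$ is small. So the right hand side is bounded below, and (\ref{nd}) follows.
\end{proof}

It therefore suffices to prove Theorem \ref{general}.

\section{The transport problem}

\subsection{The cost}
For $x\in B$ and $p\in B^T$ let $\Sigma(x,p)$ be the set of $(\alpha,\beta)\in\IR_{>0}^2$ such that
$$
\pa mn=0\quad\text{whenever}\quad a_m(x)<\alpha\ \text{ and }\ b_n(p)<\beta.
$$
This is the region under the staircase spanned by the points $(a_m(x),b_n(p))$ with $\pa mn\neq0$. We define
\begin{equation}\label{cost}
c(x,p)=\pa px+\Area\Sigma(x,p).
\end{equation}
The definition is unchanged by transposition, so every statement in this section has a transposed version.

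For $\beta>0$ let $\cM(p,\beta)$ be the set of $m\in\cM$ such that $\pa mn\neq0$ for some $n$ with $b_n(p)<\beta$. It is not empty. If $\beta_0$ exceeds all the values of the $b_n$ on $Q$, then
\begin{equation}\label{layers}
c(x,p)=\pa px+\int_0^{\beta_0}\min_{m\in\cM(p,\beta)}a_m(x)\dd\beta .
\end{equation}
Thus $c$ is Lipschitz, and $c(\cdot,p)$ is concave on each facet of $B$.

For $m\neq m'$ the function $a_m-a_{m'}$ does not vanish identically on a facet, since otherwise one of the inequalities defining $P$ would be redundant. Removing from $B$ the zero sets of these functions leaves finitely many convex open subsets of facets, which we call \emph{chambers}. They fill $B$ up to a null set.

\subsection{Reduced points}
Fix a chamber $U\subset B$. In this subsection we number $\cM$ so that $0=a_{m_1}<a_{m_2}<\dots<a_{m_r}$ on $U$. For $n\in\cN$ let $i(n)$ be the least $i$ with $\pa{m_i}n\neq0$. For $p\in B^T$ put
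$$
h_i(p)=\min\{b_n(p): i(n)\leq i\},\qquad \ell_i(p)=h_{i-1}(p)-h_i(p)\quad(i\geq2).
$$
Then $\ell_i\geq0$ and $h_r=0$. Slicing $\Sigma(x,p)$ at fixed $\alpha$ gives, for $x\in U$,
\begin{equation}\label{onU}
c(x,p)=\pa px+\sum_{i\geq2}\ell_i(p)\,a_{m_i}(x).
\end{equation}
So $c(\cdot,p)$ is affine on $U$, with slope
$$
\xi_U(p)=p+\sum_{i\geq2}\ell_i(p)\,m_i\ \in\ M_\IR/\IR m_1 .
$$
An index $i$ is a \emph{corner} of $p$ if $i=1$ or $\ell_i(p)>0$. For a corner $i$ there is an $n$ with $i(n)=i$ and $b_n(p)=h_i(p)$. We call $p$ \emph{$U$-reduced} if, for every corner $i$, such an $n$ can be chosen with $\pa{m_i}n=-1$.

Suppose that $p$ lies in a chamber $U'$ of $B^T$. Then these $n$ are unique. The resulting pairs $(m_i,n)$ are those for which $(a_m(x),b_n(p))$ is minimal, for the product order, among the pairs with $\pa mn\neq0$. They depend only on $U$ and $U'$, and in a symmetric way. Hence
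\begin{equation}\label{symm}
\text{for } (x,p)\in U\times U':\qquad p\text{ is $U$-reduced}\iff x\text{ is $U'$-reduced}.
\end{equation}

Part b) of the next lemma extends the device of sliding a point along $m_1$, used in \cite{Li2} for the bilinear cost.

\begin{lemma}\label{reduced}\text{}
\begin{itemize}
\item[a)] The map $\xi_U$ is injective on the set of $U$-reduced points.
\item[b)] For any $p\in B^T$ there is a $U$-reduced point $p'=p+\sum\delta_im_i$, with $\delta_i\geq0$, such that
$$
c(x,p')+\sum\delta_i\mu_{m_i}\geq c(x,p)\quad\text{for all }x\in B,
$$
with equality for $x\in U$.
\item[c)] On a chamber $U'$ of $B^T$ the map $\xi_U$ is affine. Its linear part is an integral matrix with non-zero determinant, equal to $\pm1$ if the points of $U'$ are $U$-reduced.
\end{itemize}
\end{lemma}

\begin{proof}
a) Lift the slope to $\xi\in M_\IR$ and write $p=\xi-\sum_{i\geq1}\ell_im_i$, where $\ell_1\in\IR$. We have $h_i=\sum_{k>i}\ell_k$. If $i(n)=i$ and $\pa{m_i}n=-1$, the inequality $b_n(p)\geq h_i$ reads
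$$
\ell_i\geq -b_n(\xi)+\sum_{k>i}\ell_k\big(1+\pa{m_k}n\big).
$$
If $p$ is reduced, $\ell_i$ is the least number (the least non-negative one if $i\geq2$) satisfying these inequalities. Thus $\xi$ determines $\ell_r,\dots,\ell_1$ successively.

b) We choose $\delta_r,\dots,\delta_1$ successively. Put $h_i'=h_i(p)-\sum_{k>i}\delta_k$. Let $\delta_i$ be the largest number, at most $\ell_i(p)$ if $i\geq2$, such that
\begin{equation}\label{constraint}
b_n\Big(p+\sum_{k\geq i}\delta_km_k\Big)\geq h_i'\quad\text{for all $n$ with } i(n)=i.
\end{equation}
By (\ref{pair}) the value $0$ is allowed, so $\delta_i\geq0$. The number $\delta_1$ is finite because $\pa{m_1}n=-1$ for some $n$.

The left hand side of (\ref{constraint}) equals $b_n(p')$. Moreover $h'_{i-1}-h'_i=\ell_i(p)-\delta_i\geq0$ and $h'_r=0$. If $i=1$ or $h'_{i-1}>h'_i$, then by maximality (\ref{constraint}) is an equality for some $n$ with $\pa{m_i}n=-1$. It follows that $h_i(p')=h_i'$ for all $i$, that $p'\in B^T$, and that $p'$ is reduced. The equality on $U$ follows from (\ref{onU}).

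Now let $x\in B$ be arbitrary. For $\alpha>0$ put $I=\{m: a_m(x)<\alpha\}$, and let $H(p)$ be the minimum of $b_n(p)$ over the $n$ which are not orthogonal to $I$. Then
$$
c(x,p')+\sum\delta_i\mu_{m_i}-c(x,p)=\int_0^\infty\Big(H(p')+\sum_{m_i\notin I}\delta_i-H(p)\Big)\dd\alpha .
$$
Let $j$ be the largest index with $\delta_j>0$ and $m_j\in I$, or $j=0$ if there is none. It suffices to prove that
$$
b_n(p')\geq H(p)-\sum_{k>j}\delta_k
$$
for every $n$ not orthogonal to $I$. If $i(n)>j$, then $n$ is orthogonal to $m_1,\dots,m_j$, and the claim follows from (\ref{pair}). If $i(n)\leq j$, then $b_n(p')\geq h_j'=h_j(p)-\sum_{k>j}\delta_k$. Since $\delta_j>0$, the index $j$ is a corner of $p$. So $h_j(p)=b_{n'}(p)$ for some $n'$ with $\pa{m_j}{n'}\neq0$, and $h_j(p)\geq H(p)$ because $m_j\in I$.

c) Denote the pairs attached to the corners by $(m^1,n^1),\dots,(m^k,n^k)$, in increasing order of the index. Then $m^1=m_1$, the chamber $U'$ lies in the facet $b_{n^k}=0$, and $\pa{m^j}{n^l}=0$ for $j<l$. The linear part of $\xi_U$ is
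$$
L:(n^k)^\perp\cap M\to M/\IZ m^1,\qquad v\mapsto v+\sum_{j\geq2}\pa v{n^{j-1}-n^j}\,m^j .
$$
Consider the endomorphism of $M\oplus\IZ^k$ given by
$$
(v,\ell)\mapsto\Big(v+\sum_j\ell_jm^j,\ \big(\pa v{n^l}-\sum_{j>l}\ell_j\big)_{l}\Big).
$$
Its second component is surjective, with kernel isomorphic to $((n^k)^\perp\cap M)\oplus\IZ$ by means of $(v,\ell_1)$. On this kernel the first component maps the summand $\IZ$ onto $\IZ m^1$ and induces $L$. So its determinant is $\pm\det L$. Eliminating $v$, this determinant is, up to sign, that of the triangular matrix $(\pa{m^j}{n^l}+1_{j>l})_{j,l}$. Hence $\det L=\pm\prod_j\pa{m^j}{n^j}$.
\end{proof}

\subsection{Conjugate functions}
Functions $\varphi$ on $B$ and $\psi$ on $B^T$ are \emph{conjugate} if
$$
\varphi(x)=\max_p\big(-c(x,p)-\psi(p)\big),\qquad \psi(p)=\max_x\big(-c(x,p)-\varphi(x)\big).
$$
They are then Lipschitz, with a uniform constant, and convex on each facet. We say that $x$ and $p$ are \emph{in contact} if $\varphi(x)+\psi(p)+c(x,p)=0$. The Hessians exist almost everywhere in the sense of Alexandrov, and we put
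$$
\rho=\frac{V}{V^T}\det\nabla^2\varphi,\qquad \sigma=\frac{V^T}{V}\det\nabla^2\psi .
$$

\begin{pro}\label{conj}
Let $\varphi,\psi$ be conjugate.
\begin{itemize}
\item[a)] If $\varphi$ is differentiable at a point $x$ of a chamber $U$, then $x$ is in contact with exactly one $U$-reduced point $\tau(x)$, and $\xi_U(\tau(x))=-\nabla\varphi(x)$. Every $p$ in contact with $x$ satisfies
\begin{equation}\label{gap}
|\tau(x)-p|\leq C\big(\psi(\tau(x))-\psi(p)\big),
\end{equation}
where $C$ depends only on the dual pair.
\item[b)] $\tau_*(\rho\lambda)\leq\lambda^T$. In particular $\int\rho\dd\lambda\leq1$, and likewise $\int\sigma\dd\lambda^T\leq1$.
\item[c)] Let $\pi$ be a measure on the contact set with absolutely continuous marginals. Then $\rho(x)\sigma(p)\geq1$ for $\pi$-almost all $(x,p)$.
\end{itemize}
\end{pro}

\begin{proof}
a) If $p$ is in contact with $x$, then $\varphi+c(\cdot,p)$ has a minimum at $x$, so $\xi_U(p)=-\nabla\varphi(x)$. For the point $p'$ of Lemma \ref{reduced} b), the function $\varphi+c(\cdot,p')$ also has a global minimum at $x$. So $p'$ is in contact with $x$, and $\psi(p')=\psi(p)+\sum\delta_i\mu_{m_i}$. This gives existence and (\ref{gap}). Uniqueness follows from Lemma \ref{reduced} a).

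b) Let $E$ be the set of points of chambers where $\nabla^2\varphi$ exists and is invertible. On $E\cap U$ the map $\nabla\varphi$ is injective, and it sends $\det\nabla^2\varphi\dd x$ to the Lebesgue measure on its image \cite{Mc}. Since $\xi_U$ is Lipschitz, the preimage in $E$ under $\tau$ of a null set is null. Thus, for almost every $x\in E$, the point $\tau(x)$ lies in a chamber and $\psi$ is differentiable there. By (\ref{symm}) we then have $\tau^T(\tau(x))=x$, so $\tau$ is injective on $E$ outside a null set. By Lemma \ref{reduced} c), $\xi_U$ preserves the measure near $\tau(x)$. Therefore $\tau_*(\rho\lambda)$ is the restriction of $\lambda^T$ to a subset.

c) For $\pi$-almost all $(x,p)$, both points lie in chambers and both Hessians exist. Near $(x,p)$ the cost is affine in each variable, and its mixed Hessian is the matrix $L$ of Lemma \ref{reduced} c). As $\varphi+\psi+c$ has a minimum at $(x,p)$,
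$$
\begin{pmatrix}\nabla^2\varphi&L\\ L^t&\nabla^2\psi\end{pmatrix}\geq0 .
$$
Since $L$ is invertible, this implies $\nabla^2\varphi>0$ and $\nabla^2\psi\geq L^t(\nabla^2\varphi)^{-1}L$. Hence $\rho\sigma\geq(\det L)^2\geq1$.
\end{proof}

\subsection{Optimal plans}
Let $g$ be a measurable function on $B$ with $|g|\leq1$ and $\int g\dd\lambda=0$, and let $0\leq\eps\leq1/2$. We minimize $\int c\dd\pi$ among the measures $\pi$ on $B\times B^T$ with marginals $(1+\eps g)\lambda$ and $\lambda^T$. By Kantorovich duality \cite[Theorem 5.10]{Vi} there are a minimizer $\pi_\eps$ and conjugate functions $\varphi_\eps,\psi_\eps$ whose contact set supports $\pi_\eps$. Conversely, if a measure with these marginals is supported in the contact set of a conjugate pair, then it is a minimizer and all minimizers are supported in that set. The case $\eps>0$ is needed only in section 5.

Let $\rho_\eps,\sigma_\eps,\tau_\eps$ be attached to $\varphi_\eps,\psi_\eps$. By Proposition \ref{conj}, the three numbers
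$$
E_1=1-\int\rho_\eps\dd\lambda,\qquad E_2=1-\int\sigma_\eps\dd\lambda^T,\qquad E_3=\int\Big(\sigma_\eps(p)-\frac1{\rho_\eps(x)}\Big)\dd\pi_\eps
$$
are non-negative. Since $\int(1+\eps g)\rho_\eps^{-1}\dd\lambda=1-E_2-E_3$, we obtain the basic identity
\begin{equation}\label{basic}
\int\frac{(\rho_\eps-1)^2}{\rho_\eps}\dd\lambda+E_1+E_2+E_3=\eps\int g\Big(1-\frac1{\rho_\eps}\Big)\dd\lambda .
\end{equation}
From now on $\varphi,\psi,\pi,\tau,\rho,\sigma$ denote the objects for $\eps=0$.

\begin{cor}\label{solution}
We have $\rho=1$ and $\sigma=1$ almost everywhere, and $\tau_*\lambda=\lambda^T$. The minimizer $\pi$ is unique and is carried by the graph of $\tau$. The function $\varphi$ is unique up to a constant.
\end{cor}

\begin{proof}
By (\ref{basic}) we have $\rho=1$, and $\sigma=1$ by symmetry. Then $\tau_*\lambda=\lambda^T$ by Proposition \ref{conj} b). So the right hand side of (\ref{gap}) has integral zero against any minimizer, which is therefore carried by the graph of $\tau$. This graph determines $\nabla\varphi$ almost everywhere, and $B$ is connected.
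\end{proof}

\section{The Ricci-flat metrics}

We fix a regular degeneration $X_s$. We put $\ddc=2i\partial\bar\partial$, so that the Laplacian of $\omega_s$ is $\Delta_sv=\tr_{\omega_s}\ddc v$.

\subsection{Tubes}
Define $\Log_s:\IT\to N_\IR$ by $|z^m|=e^{-s\pa m{\Log_sz}}$. Then $|u_m|=e^{-sa_m(\Log_s z)}$. Let $K$ be a compact set in the interior of the facet $a_m=0$, and choose $n$ with $\pa mn=-1$. The splitting $N=(m^\perp\cap N)\oplus\IZ n$ gives coordinates on $\IT$, namely $u_m$ and $d$ further characters. We write the latter as $e^{-s(x_j+iy_j)}$, where the $x_j$ are lattice coordinates on the facet.

Over a neighbourhood of $K$ in $N_\IR$ all the other $u_{m'}$ are $O(e^{-s/C})$, so $X_s$ is there a graph $u_m=-1+O(e^{-s/C})$. Thus $X_s$ contains a \emph{tube}
$$
X_s(K)\cong K\times\IR^d/\tfrac{2\pi}s\IZ^d
$$
with holomorphic coordinates $x+iy$, on which $\Log_s=x+o(1)$. If $K$ meets several facets we take the union of the tubes. Convergence on tubes always refers to the coordinates $(x,y)$ on the cover $K\times\IR^d$. A smooth function $f(x)$ with positive Hessian gives the semi-flat K\"ahler form $\ddc f$, whose metric is $\sum f_{jk}(\mathrm dx_j\mathrm dx_k+\mathrm dy_j\mathrm dy_k)$.

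The next lemma is an elementary case of the concentration of measure in \cite{BJ}.

\begin{lemma}\label{volume}
On every tube the ratio of $\omega_s^d$ to $d!\,(V^T/V)\dd x\dd y$ tends smoothly to $1$. In particular $\vol_s(X_s(K))\to\lambda(K)$.
\end{lemma}

\begin{proof}
The form $\omega_s^d$ is a constant multiple of $|\Omega|^2$. On a tube, $\Omega$ is $\pm s^d\prod_j\mathrm d(x_j+iy_j)$ times a holomorphic function $1+O(e^{-s/C})$. Thus the tube has $|\Omega|^2$-mass $(C_0+o(1))s^d\lambda(K)$, with $C_0$ independent of $K$. In view of (\ref{total}), it suffices to show the following: if $K$ is the complement in $B$ of the $\delta$-neighbourhood of the boundaries of the facets, then the mass outside $X_s(K)$ is at most $(C\delta+o(1))s^d$.

For a fixed flat metric on $\IT$, the measure $|\Omega|^2$ is a constant times the area measure of $X_s$ divided by $|\sum u_mm|^2$. Cover $N_\IR$ by cubes of side $1/s$. The area of $X_s$ over each cube is bounded, because $X_s$ has bounded degree. A cube which meets $\Log_s(X_s\cap\IT)$ lies outside $P$ or within $C/s$ of $B$, because $\sum u_m=-1$. By (\ref{nd}), a cube at distance $r/s$ from $B$ therefore carries mass at most $Ce^{-r/C}$.

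A point of $X_s\cap\IT$ outside $X_s(K)$ maps either to within $2\delta$ of the boundary of a facet, or to the complement of a neighbourhood of $B$ independent of $s$. Summing over cubes, these two regions have masses $O(\delta s^d)$ and $o(1)$.
\end{proof}

\subsection{Semipositive potentials}
Choose a smooth Hermitian metric of positive curvature on $D$, and put $\Phi_0=-s^{-1}\log\|\prod z_n^{\nu_n}\|$. A \emph{semipositive potential} is a function $\Phi$ on $X_s\cap\IT$ such that $\ddc\Phi\geq0$ and $\Phi-\Phi_0$ extends smoothly to the orbifold $X_s$. The form $\ddc\Phi$ then extends to a form cohomologous to $\omega_s$. We write $\omega_s=\ddc\phi_s$ for such a potential $\phi_s$.

The following lemma is the reason for the definition of $c$.

\begin{lemma}\label{psh}
Let $\varphi',\psi'$ be any conjugate pair. There are semipositive potentials $\Phi_s$ which converge to $\varphi'(x)$ uniformly on the tube over any compact subset of a chamber.
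\end{lemma}

\begin{proof}
For $p\in B^T$ and $\beta>0$, the equation of $X_s$ gives two expressions for the function
$$
F_{p,\beta}=\sum_{m\in\cM(p,\beta)}u_m=-1-\sum_{m\notin\cM(p,\beta)}u_m .
$$
Only finitely many different functions occur. Define
$$
\Psi_p=\frac1s\Big(\log|z^p|+\int_0^{\beta_0}\log|F_{p,\beta}|\dd\beta\Big).
$$
Over a compact subset of a chamber one term dominates the first expression. So $\Psi_p\to-c(x,p)$ there, by (\ref{layers}).

In the second expression, the variables $z_n$ with $b_n(p)<\beta$ do not appear, and the others have exponents at least $-1$. Thus $F_{p,\beta}\prod_{b_n(p)\geq\beta}z_n$ is a polynomial. In an orbifold chart, $s(\Psi_p-\Phi_0)$ is a smooth function plus
$$
\sum_nb_n(p)\log|z_n|+\int_0^{\beta_0}\log|F_{p,\beta}|\dd\beta=\int_0^{\beta_0}\log\Big|F_{p,\beta}\prod_{b_n(p)\geq\beta}z_n\Big|\dd\beta .
$$
Hence $\Psi_p$ is plurisubharmonic, and $\Psi_p-\Phi_0$ extends to a continuous map $X_s\to[-\infty,\infty)$ which is smooth where it is finite.

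Given $\delta>0$, choose finitely many points $p_j$ such that $\max_j(-c(\cdot,p_j)-\psi'(p_j))$ is within $\delta$ of $\varphi'$. Take a regularized maximum, with error at most $\delta$, of the functions $\Psi_{p_j}-\psi'(p_j)$ and of $\Phi_0$ minus a large constant. This is a semipositive potential. For large $s$ it is within $3\delta$ of $\varphi'$ on a given tube. We conclude by a diagonal argument.
\end{proof}

\subsection{The Legendre duality}

\begin{pro}\label{legendre}
There are open sets $R\subset B$ and $R^T\subset B^T$ of full measure, contained in the chambers, on which $\varphi$ and $\psi$ are smooth and satisfy
$$
\det\nabla^2\varphi=V^T/V,\qquad\det\nabla^2\psi=V/V^T .
$$
The map $\tau:R\to R^T$ is a diffeomorphism. Locally, in suitable lattice coordinates and after adding affine functions, $\tau=\nabla\varphi$ and $\psi$ is the Legendre transform of $\varphi$. In particular $\tau$ is an isometry for the Hessian metrics, under which the two tangent lattices are dual.
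\end{pro}

\begin{proof}
Let $\MA(\varphi)$ be the Monge-Amp\`ere measure of $\varphi$ on the chambers, in the sense of Alexandrov. Take $\Phi_s\to\varphi$ as in Lemma \ref{psh}. On the covers of the tubes, $(\ddc\Phi_s)^d$ converges weakly to $d!\,\MA(\varphi)\otimes\mathrm dy$ by \cite{BT}. These measures are periodic in $y$, so (\ref{total}) shows that $\MA(\varphi)$ has mass at most $V^T$. Its absolutely continuous part already has this mass, by Corollary \ref{solution}. Hence $\MA(\varphi)=(V^T/V)\dd x$.

A convex solution of this equation is smooth near every point of strict convexity \cite{Ca}, and the remaining points form a null set \cite{Mo}. Let $R_0$ and $R_0^T$ be the smooth loci of $\varphi$ and $\psi$ in the chambers. Put $R=\{x\in R_0:\tau(x)\in R_0^T\}$, and define $R^T$ symmetrically. These sets have full measure, and by (\ref{symm}) the maps $\tau$ and $\tau^T$ are inverse bijections between them.

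Let $x\in R\cap U$ and $\tau(x)\in U'$. All points of $U'$ are $U$-reduced. By Lemma \ref{reduced} a) and c), near $x$ we have $\tau=(\xi_U|_{U'})^{-1}\circ(-\nabla\varphi)$. So $R$ is open and $\tau$ is smooth. As $L$ is unimodular, there are lattice coordinates in which $c=-\sum x_jp_j$ on $U\times U'$, up to an affine function of $x$ and one of $p$. The contact condition is then the Legendre relation. It gives $\mathrm d\tau=\nabla^2\varphi=(\nabla^2\psi)^{-1}$, which is the last assertion.
\end{proof}

\subsection{Convergence on the tubes}
A compact Riemannian orbifold of real dimension $2d$ with non-negative Ricci curvature is an $\mathrm{RCD}(0,2d)$ space \cite{GKMS}. So the Bishop-Gromov inequality and the Gaussian bounds for the heat kernel \cite{JLZ} hold on $X_s$. Suppose that the diameters are bounded. Integrating the heat kernel in time, we find an exponent $r>1$ such that the Green function $\Gamma_s$ of $(X_s,\vol_s)$, normalized to mean zero, satisfies
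\begin{equation}\label{green}
\Gamma_s\geq-C,\qquad\|\Gamma_s(z,\cdot)\|_{L^r}\leq C .
\end{equation}

\begin{pro}\label{local}
The diameters of the $X_s$ are bounded. After adding constants, $\phi_s\to\varphi$ smoothly on $X_s(K)$ for every compact $K\subset R$.
\end{pro}

\begin{proof}
\emph{Step 1: a comparison form.} Take $\chi\in C_c^\infty(R)$ with $\chi=1$ near $K$, and a compact neighbourhood $K'\subset R$ of its support. For small $\eta>0$ the function $\varphi+\eta(2\chi-1)$ has positive Hessian on $K'$. Let $\Phi_s\to\varphi$ be as in Lemma \ref{psh}. On $X_s(K')$ replace $\Phi_s$ by its regularized maximum with that function. For large $s$ this changes nothing near the boundary of the tube. We get a semipositive potential $\Phi_s'$ which equals $\varphi+\eta$ on $X_s(K)$. Put $\theta_s=\ddc\Phi'_s$.

\emph{Step 2: the diameter.} We follow \cite{LT}. Let $K$ be a small ball. We have
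$$
\int_{X_s(K)}\omega_s\wedge(\ddc\varphi)^{d-1}\leq\int_{X_s}\omega_s\wedge\theta_s^{d-1}=\int_{X_s}\omega_s^d .
$$
By (\ref{total}), the Euclidean trace of $\omega_s$ has bounded mean on the convex set $K\times[0,1]^d$. So the $\omega_s$-length of the segment between two points of this set has bounded mean. By Lemma \ref{volume}, $X_s$ then contains a metric ball of radius $C$ and of measure at least $1/C$.

Suppose that a point is at distance $l>C$ from the centre of this ball. Applying the Bishop-Gromov inequality at that point, we get
$$
\frac1C\leq1-\Big(\frac{l-C}{l+C}\Big)^{2d}.
$$
This bounds $l$.

\emph{Step 3: uniform convergence.} Let now $K$ be arbitrary and put $v=\Phi_s'-\phi_s$. Then $\Delta_sv=\tr_{\omega_s}\theta_s-d\geq-d$. On $X_s(K)$ we have $\theta_s^d/\omega_s^d\to1$, so $\Delta_sv\geq-o(1)$ there, by the inequality of arithmetic and geometric means. Let $\bar v$ be the mean of $v$. By (\ref{green}) and Lemma \ref{volume},
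$$
v(z)-\bar v=\int(\Gamma_s(z,\cdot)+C)(-\Delta_sv)\dd\vol_s\leq C(1-\lambda(K))^{1-1/r}+o(1),
$$
with $C$ independent of $K$. As $v-\bar v$ has mean zero, twice this quantity bounds its $L^1$ norm.

On $X_s(K)$ we have $v=\varphi+\eta-\phi_s$. Normalize $\phi_s$ so that $\phi_s-\varphi$ has mean zero on one fixed tube, and let $K$ exhaust $R$. We find that, on each tube over a compact subset of $R$, $\phi_s-\varphi$ tends to zero in mean and is bounded below by $-o(1)$. The sub-mean value inequality for $\phi_s$, on small balls of the cover, gives the upper bound $o(1)$.

\emph{Step 4: smooth convergence.} We use Savin's theorem \cite{Sa} as in \cite{Li1}. It says that a solution of a complex Monge-Amp\`ere equation on a ball which is uniformly close to a fixed smooth strictly plurisubharmonic function, and whose right hand side is smoothly close to that of the function, is smoothly close to it on a smaller ball. By Lemma \ref{volume} and Step 3, this applies to $\phi_s$ and $\varphi$ on the covers of the tubes.
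\end{proof}

\begin{cor}\label{slag}
Let $K\subset R$ be compact. For large $s$, neighbourhoods of $X_s(K)$ and $X_s^T(\tau(K))$ are fibred by special Lagrangian tori. Dilated by $s/2\pi$, the fibres over $x$ and over $\tau(x)$ converge to dual flat tori.
\end{cor}

\begin{proof}
After the dilation, the Calabi-Yau structure near a torus $x=\mathrm{const}$ converges smoothly to a flat one on $\IR^d\times\IR^d/\IZ^d$, in which that torus is special Lagrangian with metric $\nabla^2\varphi(x)$. The form $\omega_s$ is exact on the tube. Under these conditions the tori deform to a special Lagrangian fibration, by a deformation which tends to zero; see \cite{Zh} and its use in \cite{Li1}. The duality follows from Proposition \ref{legendre}.
\end{proof}

\section{The metric mirror symmetry}

The two limits now agree locally on sets of full measure. It remains to see that these sets are glued in the same way along their complements.

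\subsection{The limit spaces}
We use two facts on $\mathrm{RCD}(0,2d)$ spaces with probability measures and bounded diameter.
\begin{itemize}
\item They form a compact class for the measured Gromov-Hausdorff convergence. Along a convergent sequence the Dirichlet energies and the spectra converge, and so do the Green operators $(-\Delta)^{-1}$ on functions of mean zero, in the strong $L^2$ sense \cite{GMS}.
\item An invertible measure preserving map between two such spaces which preserves the Dirichlet energy agrees almost everywhere with an isometry \cite[Theorem 3.2]{Gi}.
\end{itemize}

Let $Z$ be the limit of a subsequence of $(X_s,\omega_s,\vol_s)$. By Proposition \ref{local}, a small metric ball centred over $x\in R$ stays in a tube, and it converges to the ball of the same radius for the metric $\nabla^2\varphi$. After passing to a further subsequence, we get an injective local isometry of $R$ onto an open subset of $Z$. By Lemma \ref{volume}, the measure of $Z$ restricts to $\lambda$, so this subset has full measure. We may thus regard the Green operator $\cG$ of $Z$ as acting on $L^2(B,\lambda)$. In the same way let $Z^T$ and $\cG^T$ come from any subsequence of $X_s^T$.

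Fix $f\in C_c^\infty(R)$ with $\int f\dd\lambda=0$, and put
$$
\gamma=\cG f,\qquad\gamma^T=\cG^T(f\circ\tau^{-1}).
$$

\begin{lemma}\label{linear}
The function $\gamma$ is bounded and continuous on $R$. There is a constant $C$ such that, for every conjugate pair $\varphi',\psi'$ with density $\rho'$,
$$
\Big|\int(\varphi'-\varphi)f\dd\lambda+d\int\gamma\,(\rho'^{\,1/d}-1)\dd\lambda\Big|\leq C\Big(1-\int\rho'^{\,1/d}\dd\lambda\Big).
$$
\end{lemma}

\begin{proof}
By Lemma \ref{volume} there are functions $f_s$ of mean zero on $X_s$, supported in a fixed tube, which tend uniformly to $f$. Let $\gamma_s$ be the solution of $-\Delta_s\gamma_s=f_s$ with mean zero. The $\gamma_s$ are uniformly bounded by (\ref{green}). They are equicontinuous on the tubes by interior elliptic estimates. So they converge uniformly on the tubes over compact subsets of $R$, and the limit is $\gamma$.

Take $\Phi_s\to\varphi'$ as in Lemma \ref{psh}, and let $\kappa_s=(\tr_{\omega_s}\ddc\Phi_s)\vol_s$. This is a positive measure of mass $d$, and
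$$
\int(\Phi_s-\phi_s)f_s\dd\vol_s=-\int\gamma_s\dd\kappa_s .
$$
The left hand side tends to $\int(\varphi'-\varphi)f\dd\lambda$. By Proposition \ref{local}, the images of the $\kappa_s$ under the projections of the tubes converge, against functions with compact support in $R$, to the measure
$$
\kappa=\tr\big((\nabla^2\varphi)^{-1}\nabla^2\varphi'\big)\,\lambda ,
$$
where $\nabla^2\varphi'$ is the distributional Hessian. Applying the inequality of means to its absolutely continuous part gives $\kappa\geq d\,\rho'^{\,1/d}\lambda$.

The excess of $\kappa$ over $d\,\rho'^{\,1/d}\lambda$ and the mass of $\kappa_s$ lost in the limit add up to $d-d\int\rho'^{\,1/d}\dd\lambda$. Since the $\gamma_s$ are uniformly bounded and $\int\gamma\dd\lambda=0$, the estimate follows.
\end{proof}

\subsection{Comparison of the Green operators}

\begin{pro}\label{same}
We have $\gamma=\gamma^T\circ\tau$.
\end{pro}

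\begin{proof}
Put $h=\gamma-\gamma^T\circ\tau$. It is bounded and has mean zero. We consider the perturbed problem of \S3.4, for a fixed $g$, as $\eps\to0$. By compactness and the uniqueness in Corollary \ref{solution}, $\pi_\eps\to\pi$ weakly. After adding constants, $v=\varphi_\eps-\varphi$ and $v^T=\psi_\eps-\psi$ tend uniformly to zero. Since $\tau$ and $\gamma^T$ are continuous on open sets of full measure, it follows that
\begin{equation}\label{measure}
p-\tau(x)\to0\quad\text{and}\quad\gamma^T(p)-\gamma^T(\tau(x))\to0\quad\text{in $\pi_\eps$-measure.}
\end{equation}

\emph{Step 1: the size of the perturbation.} Put $E=\int(\rho_\eps-1)^2\rho_\eps^{-1}\dd\lambda$. We have $\int\rho_\eps\dd\lambda\leq1$ and $\int\rho_\eps^{-1}\dd\lambda\leq2$. By the Cauchy-Schwarz inequality,
$$
\|\rho_\eps-1\|_{L^1}\leq\sqrt E,\qquad\|1-\rho_\eps^{-1}\|_{L^1}\leq\sqrt{2E}.
$$
So (\ref{basic}) shows that $E,E_1,E_2,E_3$ are $O(\eps^2)$. As $\sigma_\eps^{-1}\leq\rho_\eps$ holds $\pi_\eps$-almost everywhere, we also have
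$$
\int\frac{(\sigma_\eps-1)^2}{\sigma_\eps}\dd\lambda^T\leq\eps\int g\,(\rho_\eps-1)\dd\lambda=O(\eps^2).
$$
For $a>0$ we have $1-a^{-1}\leq d(a^{1/d}-1)\leq a-1$, and the outer terms differ by $(a-1)^2/a$. Hence, for $a=\rho_\eps$ or $a=\sigma_\eps$, these three expressions agree in $L^1$ up to $O(\eps^2)$. Adding Lemma \ref{linear} and its transpose, we obtain
\begin{equation}\label{sum}
\int(v+v^T\circ\tau)f\dd\lambda=-\int\gamma\,(\rho_\eps-1)\dd\lambda-\int\gamma^T(\sigma_\eps-1)\dd\lambda^T+O(\eps^2).
\end{equation}

\emph{Step 2: an orthogonality relation.} The function $v(x)+v^T(p)$ is non-negative on the support of $\pi$ and non-positive on the support of $\pi_\eps$. Therefore
$$
\int|v+v^T\circ\tau|\dd\lambda=\int v\dd\lambda+\int v^T\dd\lambda^T\leq-\eps\int vg\dd\lambda=o(\eps).
$$
So the left hand side of (\ref{sum}) is $o(\eps)$. Next, since $E_3=O(\eps^2)$,
$$
\int\gamma^T(\sigma_\eps-1)\dd\lambda^T=\int\gamma^T(p)\big(\rho_\eps^{-1}(x)-1\big)\dd\pi_\eps+O(\eps^2).
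$$
Replacing $\gamma^T(p)$ by $\gamma^T(\tau(x))$ changes the last integral by at most
$$
\sqrt{2E}\,\Big(\int\big|\gamma^T(p)-\gamma^T(\tau(x))\big|^2\rho_\eps^{-1}(x)\dd\pi_\eps\Big)^{1/2}.
$$
This is $o(\eps)$, by (\ref{measure}) and because $\rho_\eps^{-1}\to1$ in $L^1$. By Step 1, the new integral equals $-\int(\gamma^T\circ\tau)(\rho_\eps-1)\dd\lambda+O(\eps^2)$. Thus (\ref{sum}) becomes
\begin{equation}\label{orth}
\int h\,(\rho_\eps-1)\dd\lambda=o(\eps).
\end{equation}

\emph{Step 3: conclusion.} Suppose that $h\neq0$, and take $g=\pm h/\|h\|_\infty$, with the sign chosen so that
\begin{equation}\label{sign}
\int(\psi\circ\tau)\,g\dd\lambda\leq0 .
\end{equation}
By (\ref{orth}), the right hand side of (\ref{basic}) is $o(\eps^2)$. So $\|\rho_\eps-1\|_{L^1}=o(\eps)$. By Proposition \ref{conj} b), the measures $(\tau_\eps)_*(\rho_\eps\lambda)$ and $\lambda^T$ differ by a mass $E_1$. Hence, uniformly for functions $k$ on $B^T$ with a given bound,
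\begin{equation}\label{test}
\int\big(k(\tau_\eps(x))-k(p)\big)\dd\pi_\eps=\eps\int(k\circ\tau_\eps)\,g\dd\lambda+o(\eps).
\end{equation}
Taking $k=\psi_\eps$ and using (\ref{gap}), we get
$$
\int|\tau_\eps(x)-p|\dd\pi_\eps\leq C\eps\int(\psi_\eps\circ\tau_\eps)\,g\dd\lambda+o(\eps).
$$
This is $O(\eps)$, so $\tau_\eps\to\tau$ in measure by (\ref{measure}). By (\ref{sign}) it is then $o(\eps)$. For Lipschitz $k$, the left hand side of (\ref{test}) is therefore at most $\Lip(k)\cdot o(\eps)$ in absolute value. Hence $\int(k\circ\tau)\,g\dd\lambda=0$ for all Lipschitz $k$. As $\tau$ is an isomorphism of measure spaces, $g=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{general} and \ref{main}]
The functions $f$ considered above are dense among the $L^2$ functions of mean zero. By Proposition \ref{same}, composition with $\tau$ is a unitary map $L^2(Z^T)\to L^2(Z)$ which intertwines the Green operators. It therefore preserves the Dirichlet energies, and $\tau$ extends to a measure preserving isometry $Z\to Z^T$.

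The two subsequences were chosen independently. So all subsequential limits of $X_s$ and of $X_s^T$ are isomorphic, which proves a). Statement b) is Proposition \ref{legendre}. Statement c) follows from Proposition \ref{local} and Corollary \ref{slag}. This proves Theorem \ref{general}, and Theorem \ref{main} follows by Lemma \ref{bhk}.
\end{proof}

\subsection{Examples}
In Theorem \ref{main}, the group $\widetilde{G}$ moves the points of a tube along its shrinking fibres, so it acts trivially in the limit. Thus $Z$ does not depend on $G$, which affects only the lattices defining the fibres. Together with the convergence of spectra, this gives a statement in which no group appears.

\begin{cor}\label{nogroup}
The hypersurfaces $z_1\cdots z_{d+2}+tW=0$ in $\IP(w)$ and $z_1\cdots z_{d+2}+tW^T=0$ in $\IP(w^T)$ have the same measured Gromov-Hausdorff limit. For every $k$, the $k$-th eigenvalues of their Laplacians on functions have the same limit.
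\end{cor}

\begin{example}
For $W=z_1^2+z_2^5z_3+z_3^5z_4+z_4^6$, one of the double planes of \cite{ABS}, Corollary \ref{nogroup} compares K3 surfaces in $\IP(3,1,1,1)$ and in $\IP(25,10,8,7)$. For $W=z_1^4z_2+z_2^4z_3+z_3^4z_4+z_4^4z_5+z_5^5$ it compares quintic threefolds with hypersurfaces of degree $256$ in $\IP(64,48,52,51,41)$.
\end{example}

\begin{example}\label{chain}
We show that the area term in (\ref{cost}) is really used. In the notation of \S2.3, Minkowski's relation shows that the facet of $m_j$ has $\lambda$-measure $q_j^T$ and the facet of $n_i$ has $\lambda^T$-measure $q_i$. Take
$$
W=z_1^2z_2+z_2^5+z_3^5+z_4^5,\qquad q=\Big(\frac25,\frac15,\frac15,\frac15\Big),\qquad q^T=\Big(\frac12,\frac1{10},\frac15,\frac15\Big).
$$
The pairings of $m_1$ with $n_1,\dots,n_4$ are $1,0,-1,-1$. The facet of $m_1$ has measure $1/2$, while those of $n_3$ and $n_4$ have total measure $2/5$. This is the obstruction of \cite{AH} to solving the equation with the bilinear cost. No chamber in the facet of $n_1$ is reduced with respect to a chamber in the facet of $m_1$. So $\tau$ sends a part of measure at least $1/10$ of the facet of $m_1$ to the facet of $n_2$, and there the staircase has positive area.
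\end{example}

\end{document}
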